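\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\sh}{sh}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\title[Buckley's theorem for rectangles]{Buckley's theorem for the strong maximal function in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<p\le2$ and every dimension $d$, we find the optimal powers of the $A_p$ constant in the weighted inequalities for the strong maximal function. The strong type exponent is Buckley's $\frac1{p-1}$, whatever the number of parameters, and the weak type exponent is $\frac1{p-1}(1-\frac1{dp})$. Both follow from mixed $A_p$--$A_\infty$ bounds with a logarithmic factor. For $p>2$ we obtain an exponent that is independent of $d$.
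\end{abstract}

\maketitle

\section{Introduction and main results}

Muckenhoupt \cite{Muc} showed that the Hardy--Littlewood maximal operator is bounded on $L^p(w)$, $1<p<\infty$, exactly when $w\in A_p$. Buckley \cite{Buc} proved that its norm is at most $C[w]_{A_p}^{1/(p-1)}$ and that this power is optimal. Hyt\"onen and P\'erez \cite{HP} refined the bound to
\begin{equation}\label{eq:mixed}
C\big([w]_{A_p}[\sigma]_{A_\infty}\big)^{1/p},\qquad \sigma=w^{1-p'}.
\end{equation}
This mixed estimate was extended to spaces of homogeneous type by Hyt\"onen, P\'erez and Rela \cite{HPR}, and to locally compact abelian groups with a covering family by Paternostro and Rela \cite{PR}.

All these settings have the engulfing property: when two base sets meet, one of them lies in a fixed dilate of the other. The aim of this paper is to prove Buckley's theorem for the basic example in which engulfing fails, the basis of rectangles in $\mathbb R^d$. We first describe the problem and what is known about it, and then state the results.

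\subsection{Strong weights and the strong maximal function}
A rectangle is a product of $d$ bounded intervals. We write $f_R$ for the average of $f$ on $R$, and $w(E)=\int_Ew$. The strong maximal function is $M_sf(x)=\sup_{R\ni x}|f|_R$. It is bounded on $L^p(w)$ if and only if $w\in A_p^*$, that is,
\[
[w]_{A_p^*}:=\sup_R\,w_R\,\sigma_R^{\,p-1}<\infty,\qquad\sigma=w^{1-p'}.
\]
We also use the Fujii--Wilson constant of this basis,
\[
[\sigma]_{A_\infty^*}:=\sup_R\frac1{\sigma(R)}\int_RM_s(\sigma\chi_R).
\]
By Jensen's inequality, $\sigma_R\le[\sigma]_{A_{p'}^*}(\sigma^{1/2})_R^2$. Since $M_s$ is bounded on $L^2$, it follows that
\begin{equation}\label{eq:FW}
[\sigma]_{A_\infty^*}\le C_d[\sigma]_{A_{p'}^*}=C_d[w]_{A_p^*}^{1/(p-1)}.
\end{equation}

Let $\alpha(p,d)$ be the infimum of the exponents $\alpha$ for which $\|M_s\|_{L^p(w)}\le C[w]_{A_p^*}^\alpha$ for all $w\in A_p^*$. Define $\beta(p,d)$ in the same way for the norm from $L^p(w)$ to $L^{p,\infty}(w)$. One-dimensional examples and iteration of Buckley's theorem give
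\[
\frac1{p-1}\le\alpha(p,d)\le\frac d{p-1}.
\]
Luque, P\'erez and Rela \cite[Section 5]{LPR} asked whether Buckley's bound holds for $M_s$. Lerner \cite{Ler} recently showed that it cannot hold without a correction: there are weights on $\mathbb R^2$, with arbitrarily large constant, such that
\begin{equation}\label{eq:Lerner}
\|M_s\|_{L^2(w)}\ge c\,[w]_{A_2^*}\big(\log[w]_{A_2^*}\big)^{1/2}.
\end{equation}
In the other direction, Ombrosi and Rey \cite{OR} proved that
\begin{equation}\label{eq:OR}
\alpha(p,d)\le\frac d{p-1}-\frac{\lfloor d/2\rfloor}{2p(p-1)},\qquad
\beta(p,d)\le\frac1p+\frac{d-1}{p-1}-\frac{\lfloor d/2\rfloor}{2p(p-1)}.
\end{equation}
Their argument is planar and is then iterated, so both exponents grow linearly with $d$.

\subsection{Our contribution}\label{subsec:results}
The proof of \eqref{eq:mixed} in \cite{HPR,PR} combines a sharp reverse H\"older inequality with a weak type bound that comes from Vitali's lemma. For rectangles, a sharp reverse H\"older inequality is available \cite{LPR}. It is costly to use, however, because the norm of $M_s$ on $L^{1+\varepsilon}$ has order $\varepsilon^{-d}$.

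Our first result takes its place. A family $\mathcal S$ of rectangles is \emph{sparse} if there are disjoint sets $E_Q\subset Q$, $Q\in\mathcal S$, with $|E_Q|\ge|Q|/2$. The union of a family $\F$ is denoted by $\sh\F$.

\begin{theorem}[Overlap of sparse families]\label{thm:overlap}
Let $1<p<\infty$, $w\in A_p^*$ and $\sigma=w^{1-p'}$. Let $\mathcal S$ be a finite sparse family of dyadic rectangles in $\mathbb R^d$, and put $N=\sum_{Q\in\mathcal S}\chi_Q$. There is $C=C(p,d)$ such that, for all $\ell\ge\log(e+[w]_{A_p^*})$,
\begin{equation}\label{eq:overlap}
\sigma\big(\{N>C\ell^{6d+1}[\sigma]_{A_\infty^*}\}\big)\le e^{-\ell}\sigma(\sh\mathcal S).
\end{equation}
If $\sigma_Q\le4\sigma_{Q'}$ for all $Q,Q'\in\mathcal S$, then $[\sigma]_{A_\infty^*}$ can be replaced by $[\sigma]_{A_\infty^*}^{1-1/d}$.
\end{theorem}

The point is that the $A_\infty^*$ constant enters linearly in every dimension. This leads to the main theorem.

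\begin{theorem}\label{thm:main}
Let $d\ge1$, $1<p\le2$ and $\kappa=(9d+3)/p$. There is $C=C(p,d)$ such that every $w\in A_p^*$ satisfies
\begin{align}
\|M_s\|_{L^p(w)}&\le C\big([w]_{A_p^*}[\sigma]_{A_\infty^*}\big)^{1/p}\log^\kappa(e+[w]_{A_p^*}),\label{eq:strong}\\
\|M_s\|_{L^p(w)\to L^{p,\infty}(w)}&\le C\big([w]_{A_p^*}[\sigma]_{A_\infty^*}^{1-1/d}\big)^{1/p}\log^\kappa(e+[w]_{A_p^*}).\label{eq:weak}
\end{align}
The optimal exponents are
\begin{equation}\label{eq:exponents}
\alpha(p,d)=\frac1{p-1},\qquad\beta(p,d)=\frac1{p-1}\Big(1-\frac1{dp}\Big).
\end{equation}
\end{theorem}

In particular, the $A_2$ bound for $M_s$ is linear up to a logarithmic factor in every dimension. By \eqref{eq:Lerner}, some such factor is necessary. We have not optimized $\kappa$.

Our argument does not determine the exponents for $p>2$. In that range it gives the following bound, which improves the strong type exponent in \eqref{eq:OR} for every $d\ge2$ and removes its dependence on $d$.

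\begin{theorem}\label{thm:large}
For $d\ge1$, $2<p<\infty$ and $w\in A_p^*$,
\[
\|M_s\|_{L^p(w)}\le C\big([w]_{A_p^*}^2[\sigma]_{A_\infty^*}\big)^{1/p}\log^{(6d+2)/p}(e+[w]_{A_p^*}).
\]
Hence $\frac1{p-1}\le\alpha(p,d)\le\frac1{p-1}+\frac1p$.
\end{theorem}

The proofs have two parts. For Theorem \ref{thm:overlap}, we show that a $\sigma$-typical point that lies in many members of $\mathcal S$ also lies in many long \emph{nested} chains of rectangles. These chains are built from intersections of members of $\mathcal S$, and the $A_\infty^*$ condition limits their number. Intersections are also the key to the planar argument of \cite{OR}, and Lemma \ref{lem:lattice} reflects the hyperbolic region in the example of \cite{Ler}.

The second part passes from sparse families to all rectangles. This is not automatic, since sparse domination fails for $M_s$ \cite{BCOR}. We use a covering lemma and a local square function estimate to do it with only a logarithmic loss.

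\subsection{Outline}
Section \ref{sec:prelim} contains the example behind the lower bound for $\beta(p,d)$, the reduction to a finite dyadic model, the covering lemma (Lemma \ref{lem:cover}), and the martingale and combinatorial lemmas that we need. The results of Section \ref{subsec:results} are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $c$ denote positive constants that depend only on $p$ and $d$. We write $[r]=\{1,\dots,r\}$ and order $\mathbb Z^d$ coordinatewise.

\begin{example}\label{ex:power}
We take products of Buckley's power weights. For $m\ge2$, let
\[
\sigma(x)=\prod_{i=1}^d|x_i|^{1/m-1},\qquad w=\sigma^{1-p},\qquad g=\sigma\chi_{[0,1]^d}.
\]
Then $[w]_{A_p^*}\approx m^{d(p-1)}$ and $\int g=\int g^pw=m^d$. There are at least $cm^{d-1}$ points $k\in\mathbb Z^d$ with $k\ge0$ and $\sum_ik_i=m$. The corresponding rectangles $\prod_i[2^{k_i},2^{k_i+1})$ are disjoint, each has $w$-measure at least $c2^{mp}$, and on each of them $M_sg\ge m^d2^{-m-d}$. Hence
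\[
\|M_s\|^p_{L^p(w)\to L^{p,\infty}(w)}\ge c\,m^{dp-1},\qquad\text{so}\qquad\beta(p,d)\ge\frac{dp-1}{dp(p-1)}.
\]
\end{example}

\subsection*{The finite model}
Let $\D$ be the family of dyadic rectangles in $[0,1)^d$ whose sides have length at least $2^{-n}$, and let $M$ be its maximal operator. From now on all functions are constant on the cubes of side $2^{-n}$, and all sets are unions of such cubes. No constant will depend on $n$.

It is enough to work in this model. By the one-third trick, $M_s$ is dominated by the maximal operators of $3^d$ product dyadic grids. By monotone convergence we may keep only finitely many rectangles of one grid. They lie in disjoint cubes of the grid, which we treat separately and rescale. Replace $\sigma$ and the function $g\ge0$ by their averages $\sigma^n$ and $g^n$ on the cubes of side $2^{-n}$, and replace $w$ by $w^n=(\sigma^n)^{1-p}$. By H\"older's inequality, this increases neither $\int g^pw$ nor the constants of the weights, taken over $\D$. Since $w^n\to w$ almost everywhere, Fatou's lemma recovers the original inequalities.

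Put $A=[w]_{A_p^*}$ and $L=[\sigma]_{A_\infty^*}$. Thus, for $H\in\D$,
\[
w_H\sigma_H^{p-1}\le A,\qquad\int_HM(\sigma\chi_H)\le L\sigma(H).
\]
By \eqref{eq:FW} and Chebyshev's inequality, we can fix $\Lambda=CA^{1/(p-1)}\ge\max\{L,8\}$ such that $\sigma\ge\sigma_H/\Lambda$ on at least three quarters of each $H$. For $\lambda\in2^{\mathbb Z}$, let $\psi_\lambda$ be the characteristic function of $\{\lambda/\Lambda\le\sigma\le8\lambda\}$. Then
\begin{equation}\label{eq:psi}
\begin{gathered}
(\psi_\lambda)_H\ge\tfrac12\quad\text{if }\lambda\le\sigma_H<2\lambda,\\
\sum_\lambda\psi_\lambda\le C\log\Lambda,\qquad\sum_\lambda\lambda\psi_\lambda\le2\Lambda\sigma.
\end{gathered}
\end{equation}

A rectangle $H\in\D$ has \emph{generation} $k=k(H)\in\{0,\dots,n\}^d$ if its $i$-th side has length $2^{-k_i}$. Let $R_k(x)$ be the rectangle of generation $k$ that contains $x$, and put $\E_kf(x)=f_{R_k(x)}$. Then $\E_k=\E^1_{k_1}\cdots\E^d_{k_d}$, where $\E^i_t$ averages in the variable $x_i$. Define
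\[
\Delta^i_t=\E^i_{t+1}-\E^i_t\quad(t<n),\qquad\Delta^i_n=\mathrm{Id}.
\]
The last convention allows us to treat boundary terms as differences. If $H$ has generation $k$ and $I\subset[d]$, the function
\[
\Big|\prod_{i\in I}\Delta^i_{k_i}\prod_{i\notin I}\E^i_{k_i}f\Big|
\]
is constant on $H$. We call its value $\Delta^I_Hf$, and we omit $I$ when $I=[d]$. This value depends only on $f\chi_H$. By orthogonality, for every set $U$,
\begin{equation}\label{eq:Bessel}
\sum_{H\subset U}(\Delta_Hf)^2|H|\le2^d\int_Uf^2.
\end{equation}

We record some standard facts. Doob's inequality gives $\|Mf\|_r\le(r')^d\|f\|_r$. In particular,
\begin{equation}\label{eq:halo}
|\sh\F|\le C|E\cap\sh\F|\qquad\text{if }|H\cap E|\ge|H|/4\text{ for all }H\in\F.
\end{equation}
By duality, it also gives for every sparse family $\mathcal S$ and $r>1$
\begin{equation}\label{eq:moments}
\int\Big(\sum_{Q\in\mathcal S}\chi_Q\Big)^r\le(2r^d)^r|\sh\mathcal S|.
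\end{equation}
A sequence $a_H\ge0$ is \emph{$K$-Carleson} if $\sum_{H\subset U}a_H|H|\le K|U|$ for every set $U$. In that case the layer cake formula gives, for all $b_H\ge0$,
\begin{equation}\label{eq:Carleson}
\sum_Ha_Hb_H|H|\le K\int\max_{H\ni x}b_H\,dx.
\end{equation}
Conversely, for all $b_H\ge0$ there is a sparse family $\mathcal S\subset\{H:b_H>0\}$ with
\begin{equation}\label{eq:select}
\int\max_{H\ni x}b_H\,dx\le C\sum_{Q\in\mathcal S}b_Q|Q|.
\end{equation}
This is the selection of C\'ordoba and Fefferman \cite{CF}. Go through the rectangles in decreasing order of $b_H$, keep those that are at most half covered by the ones already kept, and apply \eqref{eq:halo} to each level set.

\subsection*{A covering lemma}
Let $G$ be a function with values in a Euclidean space. For $\F\subset\D$, set
\[
V_i^\F G(x)=\sum_{t<n}\max\big\{(\Delta_H^{\{i\}}G)^2:\ x\in H\in\F,\ k_i(H)=t\big\},
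\]
where an empty maximum is $0$. Then
\begin{equation}\label{eq:V}
V_i^\F G\le\sum_{t<n}\big(M\Delta_t^i(G\chi_{\sh\F})\big)^2,\qquad\int V_i^\F G\le4^d\int_{\sh\F}|G|^2.
\end{equation}
For $\R\subset\D$ and $\varepsilon>0$, define the enlarged family
\[
\R^\varepsilon=\{H\in\D:\ H\subset Q\text{ and }|G_H-G_Q|\le\varepsilon\text{ for some }Q\in\R\}.
\]
When $d=1$, the bounds $v_Q\le1$ for $Q\in\R$ imply $v(\sh\R)\le|\sh\R|$. For rectangles we obtain a similar conclusion by testing $v$ on $\R^\varepsilon$.

\begin{lemma}\label{lem:cover}
Let $\R\subset\D$, $0<\varepsilon\le1$ and $v\ge0$. Suppose that
\begin{enumerate}
\item[$(a)$] $v_H\le1$ for all $H\in\R^\varepsilon$;
\item[$(b)$] $\int V_i^\F G\le|\sh\F|$ for all $\F\subset\R^\varepsilon$ and all $i$.
\end{enumerate}
Then $v(\sh\R)\le C\varepsilon^{-2d}|\sh\R|$.
\end{lemma}

\begin{proof}
A \emph{layer of rank $r$} is the family of all $H\in\D$ with prescribed values of $k_{r+1}(H),\dots,k_d(H)$. Let $K_r(\varepsilon)$ be the best constant in $v(\sh\R)\le K|\sh\R|$, over all $G$, $v$ and $\R$ as in the statement, when $\R$ lies in a layer of rank $r$ and $\R^\varepsilon$ is formed within that layer. Rectangles of one generation are disjoint, so $K_r(\varepsilon)\le(n+1)^r$. We claim that, for $r\ge1$ and $D=64\cdot4^d$,
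\begin{equation}\label{eq:recursion}
K_r(\varepsilon)\le(1+D\varepsilon^{-2})K_{r-1}(\varepsilon/4)+\frac{32}D\,K_r(\varepsilon/2).
\end{equation}
Given this, the finite numbers $\kappa_r=\sup_{\varepsilon\le1}\varepsilon^{2r}K_r(\varepsilon)$ satisfy $\kappa_0\le1$ and $\kappa_r\le C\kappa_{r-1}+\kappa_r/2$. So $\kappa_d\le C$, as required.

To prove \eqref{eq:recursion}, let $\F=\R^{3\varepsilon/4}$ and $\F_t=\{H\in\F:k_r(H)=t\}$. Every $\F'\subset\F_t$ lies in a layer of rank $r-1$ and satisfies $(\F')^{\varepsilon/4}\subset\R^\varepsilon$. Hence $v(\sh\F')\le K_{r-1}(\varepsilon/4)|\sh\F'|$. We apply this to $\F_n$ and to the level sets of each term of $V_r^\F G$. By $(b)$, both $v(\sh\F_n)$ and $\int v\,V_r^\F G$ are at most $K_{r-1}(\varepsilon/4)|\sh\R|$. Thus the first term in \eqref{eq:recursion} accounts for the part of $\sh\R$ outside the set
\[
Z=\{V_r^\F G\le\varepsilon^2/D\}\setminus\sh\F_n.
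\]

Now fix $Q\in\R^{\varepsilon/2}$ and $x\in Q\cap Z$. Bisect $Q$ repeatedly in direction $r$, always keeping the half that contains $x$. Since $x\notin\sh\F_n$, there is a first rectangle $P$ in this sequence with $|G_P-G_Q|>\varepsilon/4$, and all its predecessors belong to $\F$. So the martingale formed by the averages of $G$ moves by more than $\varepsilon/4$ while the sum of its squared increments is at most $\varepsilon^2/D$.

The size of each increment is known one step in advance. We can therefore stop the martingale before that sum exceeds $\varepsilon^2/D$. By Kolmogorov's inequality, the rectangles $P$, which are disjoint, have total measure at most $16|Q|/D$. The parent of each $P$ is in $\F$, so $v(P)\le2|P|$. Hence $(v\chi_Z)_Q\le32/D$ for every $Q\in\R^{\varepsilon/2}$. The definition of $K_r(\varepsilon/2)$, applied to the weight $Dv\chi_Z/32$, gives the second term in \eqref{eq:recursion}.
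\end{proof}

\subsection*{Martingale estimates}
Let $X_t$ be a real dyadic martingale with $X_0=0$, and put $S_t^2=\sum_{j<t}|X_{j+1}-X_j|^2$. Since $\exp(yX_t-y^2S_t^2/2)$ is a supermartingale for every real $y$, we have the well-known inequality (see \cite{CWW})
\begin{equation}\label{eq:gauss}
\mathbb P\big(|X_t|\ge u\text{ and }S_t^2\le s\text{ for some }t\big)\le2e^{-u^2/(2s)}.
\end{equation}
The next two lemmas iterate it over the variables, an idea that goes back to Pipher \cite{Pip}.

\begin{lemma}\label{lem:CWW}
Let $R\in\D$ have generation $k$, and let $J\subset[d]$. For $i\in J$, let $\tau_i:R\to\{k_i,\dots,n\}$ depend only on $x_1,\dots,x_i$. Put
\begin{equation}\label{eq:box}
W(x)=\{m:\ k_i\le m_i<\tau_i(x)\text{ for }i\in J,\ \ m_i=n\text{ for }i\notin J\},
\end{equation}
\[
Df(x)=\sum_{m\in W(x)}\Delta^1_{m_1}\cdots\Delta^d_{m_d}f(x),\qquad Sf(x)^2=\sum_{m\in W(x)}(\Delta_{R_m(x)}f)^2.
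\]
Then, for $\ell\ge1$,
\[
\int_R\big(|Df|^2-(384\ell)^{\#J}(Sf)^2\big)_+\le Ce^{-2\ell}\int_Rf^2.
\]
\end{lemma}

\begin{proof}
Consider first one martingale, with $X^*=\max_t|X_t|$. Suppose that $|X_t|>2u$ and $S_t^2\le u^2/(24\ell)$ for some $t$. When $|X|$ first exceeds $u$, it is then at most $3u/2$. Applying \eqref{eq:gauss} from that time on, we see that this event has probability at most $2e^{-3\ell}\mathbb P(X^*>u)$. The event occurs whenever $2u<|X_t|\le4u$ and $X_t^2>384\ell S_t^2$. Summing over $u\in2^{\mathbb Z}$ and using Doob's inequality, we get
\begin{equation}\label{eq:one}
\E\max_t(X_t^2-384\ell S_t^2)_+\le Ce^{-3\ell}\,\E X_n^2.
\end{equation}

We now prove the lemma by induction on $\#J$, with the constant $C\ell^{\#J}e^{-3\ell}$. The case $J=\emptyset$ is trivial. Let $j=\max J$, and let $D'$ and $S'$ correspond to $J\setminus\{j\}$. The functions $\tau_i$ with $i<j$ do not depend on $x_j$, so $D'$ commutes with $\Delta^j_t$. Moreover,
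\[
Df=\sum_{k_j\le t<\tau_j}\Delta^j_tD'f,\qquad(Sf)^2=\sum_{k_j\le t<\tau_j}(S'\Delta_t^jf)^2.
\]
By telescoping, $|D'f|\le2^dM(f\chi_R)$. Apply \eqref{eq:one} to $D'f$ in the variable $x_j$, and then the induction hypothesis to each $\Delta^j_tf$. The errors can be summed because $\sum_{k_j\le t<n}\int_R|\Delta^j_tf|^2\le\int_Rf^2$.
\end{proof}

For two functions $g,\psi\ge0$, put
\begin{equation}\label{eq:e}
e_H=\sum_{I\subset[d]}(\Delta^I_Hg)^2\,(\Delta_H^{[d]\setminus I}\psi)^2.
\end{equation}

\begin{lemma}\label{lem:local}
Let $Q\in\D$, $\ell\ge1$ and $v\ge0$. Suppose that $v_H\le1$ whenever $H\subset Q$ and $g_H\psi_H>0$. If $g_Q\psi_Q>0$, then
\[
v\Big(\Big\{x\in Q:\sum_{H:\,x\in H\subset Q}e_H\le\tfrac12(32\ell)^{-d}g_Q^2\psi_Q^2\Big\}\Big)\le16d\,e^{-\ell}|Q|.
\]
\end{lemma}

\begin{proof}
For $0\le r\le d$, $I\subset[r]$ and $H\subset Q$, let $\pi_r(H,I)=(\Delta_H^Ig)^2(\Delta_H^{[r]\setminus I}\psi)^2$.

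Fix $r\ge1$, $I\subset[r-1]$ and $H$ with $\pi:=\pi_{r-1}(H,I)>0$. For $x\in H$ and $k_r(H)\le t\le n$, let $H_t\ni x$ be obtained from $H$ by shrinking its $r$-th side to length $2^{-t}$. Below, $I'$ runs over the two sets $I$ and $I\cup\{r\}$. We first show that the set
\[
Z=\Big\{x\in H:\ \sum_{t,I'}\pi_r(H_t,I')<\frac\pi{32\ell}\Big\}
\]
satisfies $v(Z)\le8e^{-\ell}|H|$.

We have $\pi_{r-1}(H_t,I)=a_t^2b_t^2$ for two martingales $a_t,b_t$ in the variable $x_r$; the other variables affect only their signs. Call their initial values $a$ and $b$. For $t<n$, the two numbers $\pi_r(H_t,I')$ are $a_t^2|b_{t+1}-b_t|^2$ and $|a_{t+1}-a_t|^2b_t^2$. For $t=n$ both equal $a_n^2b_n^2$. Hence on $Z$ there is a first time $\tau$ at which $|a_\tau-a|>|a|/2$ or $|b_\tau-b|>|b|/2$. In the first case $\sum_{t<\tau}|a_{t+1}-a_t|^2\le a^2/(8\ell)$, and the second case is symmetric. By \eqref{eq:gauss}, $Z$ is covered by disjoint rectangles $H_\tau$ of total measure at most $4e^{-\ell}|H|$. Neither $g$ nor $\psi$ vanishes identically on $H_{\tau-1}$, so $v(H_\tau)\le2|H_\tau|$. This proves the bound for $v(Z)$.

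Now define functions on $H$ recursively by $\Sigma_d(H,I)=\pi_d(H,I)$ and $\Sigma_{r-1}(H,I)=\sum_{t,I'}\Sigma_r(H_t,I')$. Then $\Sigma_0(Q,\emptyset)$ is the sum in the statement. It suffices to show that, whenever $\pi_r(H,I)>0$,
\begin{equation}\label{eq:localind}
\int_H\Big(1-(32\ell)^{d-r}\frac{\Sigma_r(H,I)}{\pi_r(H,I)}\Big)_+v\le8(d-r)e^{-\ell}|H|.
\end{equation}
This is trivial for $r=d$. To pass from $r$ to $r-1$, list the numbers $32\ell\,\pi_r(H_t,I')/\pi$ by increasing $t$ and truncate their running sum at $1$. This gives weights $0\le c_{t,I'}\le32\ell\,\pi_r(H_t,I')/\pi$, constant on $H_t$. Their sum is at most $1$, and it equals $1$ off $Z$. So, off $Z$,
\[
1-(32\ell)^{d-r+1}\frac{\Sigma_{r-1}(H,I)}\pi\le\sum_{t,I':\,c_{t,I'}>0}c_{t,I'}\Big(1-(32\ell)^{d-r}\frac{\Sigma_r(H_t,I')}{\pi_r(H_t,I')}\Big)_+.
\]
By \eqref{eq:localind}, the integral of the right side against $v$ is at most $8(d-r)e^{-\ell}|H|$. Adding $v(Z)$ completes the induction.
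\end{proof}

The next lemma moves all the differences in \eqref{eq:e} onto $\psi$. It is a weighted dyadic form of an inequality of Merryfield \cite{Mer}; see also Brossard \cite{Bro}. We call $(s_H)_{H\in\D}$ a \emph{supermartingale} if $s_{H'}+s_{H''}\le2s_H$ whenever $H',H''$ are the halves of $H$ in some direction.

\begin{lemma}\label{lem:Merryfield}
If $T\ge2$ and $(s_H)$ is a supermartingale with values in $[1/T,T]$, then
\[
\sum_H\frac{e_H}{s_H}|H|\le C(\log T)^{2d}\sum_H\frac{g_H^2(\Delta_H\psi)^2}{s_H}|H|.
\]
\end{lemma}

\begin{proof}
Let $\gamma=1/(2+\log T)$, so that $s_H^{1-\gamma}\approx s_H$. It suffices to prove the one-variable inequality
\begin{equation}\label{eq:move}
\sum_{t\le n}\E\,\frac{|\Delta_ta|^2b_t^2}{s_t^{1-\gamma}}\le C\gamma^{-2}\sum_{t\le n}\E\,\frac{a_t^2|\Delta_tb|^2}{s_t^{1-\gamma}}
\end{equation}
for dyadic martingales $a_t,b_t$ and a positive supermartingale $s_t$. Indeed, applied in the variable $x_i$ with the other sides of $H$ fixed, it replaces $I$ by $I\setminus\{i\}$ in \eqref{eq:e}.

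Consider a step in which $(a,b,s)$ moves to $(a\pm\alpha,b\pm\beta,s_\pm)$. We bound from below the mean increment of $a^2b^2/s^{1-\gamma}$. By homogeneity and monotonicity we may take $s=1$ and $s_\pm=1\pm u$. Then $s_\pm^{1-\gamma}=m(1\pm u')$, where $|u'|\le|u|$ and $m\le1-\gamma u^2/4$. With $Y=ab+\alpha\beta$ and $Z=a\beta+\alpha b$, the new mean is
\begin{align*}
\frac12\sum_\pm\frac{(Y\pm Z)^2}{m(1\pm u')}&=\frac1m\Big(Y^2+\frac{(Z-u'Y)^2}{1-u'^2}\Big)\\
&\ge Y^2+\frac\gamma4u'^2Y^2+(Z-u'Y)^2\ge Y^2+\frac\gamma8Z^2.
\end{align*}
Now $Y^2\ge a^2b^2-2|\alpha b||a\beta|$ and $Z^2\ge\frac12\alpha^2b^2-a^2\beta^2$. Hence the mean increment is at least
\[
\Big(\frac\gamma{32}\alpha^2b^2-\frac{33}\gamma a^2\beta^2\Big)s^{\gamma-1}.
\]
Summing over $t<n$ gives \eqref{eq:move}, because the term $t=n$ on each side is $\E\,a_n^2b_n^2/s_n^{1-\gamma}$.
\end{proof}

\subsection*{Two combinatorial lemmas}
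The first is the usual halving argument for intervals; compare \cite{Kar}.

\begin{lemma}\label{lem:intervals}
From any list of $N$ closed intervals one can choose at least $N/(1+\log_2N)$ and divide them into groups, so that each group has a common point and intervals in different groups are disjoint.
\end{lemma}

\begin{proof}
Choose a point such that at most half of the intervals lie strictly on each side of it. The intervals that contain it form a group. Repeat on both sides. There are at most $1+\log_2N$ rounds, and the groups formed in one round are separated from each other. Keep the round that uses the most intervals.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $\LL\subset\mathbb Z^d$ be finite, nonempty and closed under the coordinatewise maximum $\vee$.
\begin{enumerate}
\item[$(a)$] There are positive integers $c_1,\dots,c_d$ with $\prod_ic_i\ge\#\LL/(1+\log\#\LL)^d$ and a map $\Gamma:[c_1]\times\dots\times[c_d]\to\LL$ with the following property. The coordinate $\Gamma_i(j)$ depends only on $j_1,\dots,j_i$, is nondecreasing in each of them, and is strictly increasing in $j_i$.
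\item[$(b)$] Every antichain in $\LL$ has at most $C(\#\LL)^{1-1/d}$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=1$ being clear. For $u\in\mathbb Z^{d-1}$ and $f\ge1$, let
\[
F_u=\{t:(u,t)\in\LL\},\qquad\LL_f=\{u:\#F_u\ge f\}.
\]
If $F_u$ and $F_{u'}$ are nonempty, the one with the larger minimum is contained in $F_{u\vee u'}$. So each $\LL_f$ is closed under $\vee$. Also $\sum_f\#\LL_f=\#\LL$ and $\#\LL_f\le\#\LL/f$.

$(a)$. There is $f$ with $f\,\#\LL_f\ge\#\LL/(1+\log\#\LL)$. For $u\in\LL_f$ and $h\le f$, let $t_h(u)$ be the $h$-th largest element of $F_u$. If $u\le u'$ in $\LL_f$, then $t_h(u)\le t_h(u')$. This is clear if $t_h(u)<\min F_{u'}$, and otherwise the $h$ largest elements of $F_u$ belong to $F_{u'}$. Let $\Gamma'$ be the map given by induction for $\LL_f$. Set $c_d=f$ and
\[
\Gamma(j',j_d)=\big(\Gamma'(j'),\,t_{f+1-j_d}(\Gamma'(j'))\big).
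\]

$(b)$. An antichain projects injectively onto a set $P\subset\mathbb Z^{d-1}$. Let $P_f$ consist of those $u\in P$ for which the longest chain in $P$ with top element $u$ has exactly $f$ elements. Each $P_f$ is an antichain. Along an increasing chain in $P$, the last coordinates of the original points strictly decrease. Taking maxima with the point above $u$ shows that $P_f\subset\LL_f$. With $F=\lceil(\#\LL)^{1/d}\rceil$, the induction hypothesis gives
\[
\#P\le C\sum_{f<F}\Big(\frac{\#\LL}f\Big)^{1-\frac1{d-1}}+\#\LL_F\le C(\#\LL)^{1-1/d}.\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:overlap}]
Fix an integer $\ell\ge\log\Lambda$. In Steps 1--3 we discard sets of total $\sigma$-measure at most $Ce^{-\ell}\int N^d\sigma$. In Step 4 we bound $N$ at the remaining points.

Step 1. We attach a stopping rectangle to each $Q\in\mathcal S$ and $x\in Q$. Let $k=k(Q)$. Successively for $i=1,\dots,d$, let $\tau_i=\tau_i^Q(x)$ be the least $t\ge k_i$ such that
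\[
\E_{(\tau_1,\dots,\tau_{i-1},t,k_{i+1},\dots,k_d)}\sigma(x)>e^{2\ell}\,\E_{(\tau_1,\dots,\tau_{i-1},k_i,\dots,k_d)}\sigma(x),
\]
and let $\tau_i=n$ if there is no such $t$. Then $\tau_i^Q$ depends only on $x_1,\dots,x_i$. For fixed $x_1,\dots,x_{i-1}$ it is a stopping time in $x_i$, and
\begin{equation}\label{eq:thin}
\{x_i:\tau_i^Q<n\}\text{ has relative measure at most $e^{-2\ell}$ in the $i$-th side of $Q$.}
\end{equation}
The rectangles $P^Q(x)=R_{\tau^Q(x)}(x)$ form a partition of $Q$. On each of them, $\tau^Q$ is constant and the average of $\sigma$ is at most $(2e^{2\ell})^d\sigma_Q$.

Let $b=2e^{2d+2}\ell^d$. After discarding a set, we may assume for all $Q\in\mathcal S$ containing $x$ that
\begin{equation}\label{eq:P1}
\#\{Q'\in\mathcal S:\ Q'\supset P^Q(x),\ \sigma_{Q'}\ge\sigma_Q/4\}\le b.
\end{equation}
To see this, for $\lambda\in2^{\mathbb Z}$ let $N_\lambda$ be the sum of $\chi_{Q'}$ over those $Q'\in\mathcal S$ with $\sigma_{Q'}\ge\lambda/4$. If $\lambda\le\sigma_Q<2\lambda$ and \eqref{eq:P1} fails, then $P^Q(x)\subset\{N_\lambda>b\}$. By \eqref{eq:moments} with $r=\ell$, the points where this happens have $\sigma$-measure at most
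\[
Ce^{2d\ell}\sum_\lambda\lambda\int_{\{N_\lambda>b\}}N_\lambda\le Ce^{2d\ell}\,b\Big(\frac{2\ell^d}b\Big)^\ell\sum_\lambda\lambda\int N_\lambda\le Ce^{-\ell}\int N\sigma.
\]

Step 2. Define
\[
a_H=\sum_\lambda(\Delta_H\psi_\lambda)^2.
\]
By \eqref{eq:psi} and \eqref{eq:Bessel}, this sequence is $C\ell$-Carleson. We show that it is not small below an intersection of members of $\mathcal S$.

Let $\mathcal T\subset\mathcal S$ have between $1$ and $d$ members, with nonempty intersection $R$. The generation of $R$ is $k^{\mathcal T}=\bigvee_{Q\in\mathcal T}k(Q)$. On $R$, put $\tau^{\mathcal T}=\bigvee_{Q\in\mathcal T}\tau^Q$. For a nonempty $J\subset[d]$, let $W^{\mathcal T,J}(x)$ be the box \eqref{eq:box} formed with $k^{\mathcal T}$ and $\tau^{\mathcal T}$. We claim that, for $x\in R$ outside a set of $\sigma$-measure $Ce^{-\ell}\sigma(R)$,
\begin{equation}\label{eq:P2}
\tau_i^{\mathcal T}(x)<n\text{ for all }i\in J\quad\Longrightarrow\quad\sum_{m\in W^{\mathcal T,J}(x)}a_{R_m(x)}\ge c\,\ell^{-d}.
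\end{equation}
Summed over $\mathcal T$ and $J$, these exceptional sets have measure at most $Ce^{-\ell}\int N^d\sigma$. We discard them all.

To prove the claim, write $k=k^{\mathcal T}$. Let $\tau_i=\tau_i^{\mathcal T}$ for $i\in J$ and $\tau_i=n$ otherwise. Each $\tau_i$ depends only on $x_1,\dots,x_i$ and is a stopping time in $x_i$. The rectangles $R_{\tau(x)}(x)$ partition $R$, and we call them cells. Let $U$ be the union of the cells on which $\tau_i<n$ for all $i\in J$. For $I\subset J$, let $\tau^I$ be $\tau$ with $\tau_i$ replaced by $k_i$ for $i\in I$. If $I\ne\emptyset$, then
\begin{equation}\label{eq:faces}
\int_U\E_{\tau^I(x)}\sigma(x)\,dx\le e^{-2\ell}\sigma(R).
\end{equation}
Indeed, pick $i\in I$, enlarge $U$ to $\{\tau_i<n\}$, and integrate in the order $x_d,\dots,x_1$. In each variable $x_j$ with $j\neq i$, optional stopping replaces $\tau^I_j$ by $k_j$. When we reach $x_i$, the average of $\sigma$ does not depend on this variable. Some $Q\in\mathcal T$ has the same $i$-th side as $R$, and $\tau_i^Q\le\tau_i$. So \eqref{eq:thin} supplies the factor $e^{-2\ell}$.

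By \eqref{eq:faces}, the cells in $U$ on which $\E_{\tau^I}\sigma>2^{-d-3}\Lambda^{-1}\E_\tau\sigma$ for some $I\neq\emptyset$ have total $\sigma$-measure at most $C\Lambda e^{-2\ell}\sigma(R)$. Take any other cell in $U$, and choose $\lambda\in2^{\mathbb Z}$ with $\lambda\le\E_\tau\sigma<2\lambda$ on it. Then $\E_\tau\psi_\lambda\ge1/2$, while $\E_{\tau^I}\psi_\lambda\le\Lambda\lambda^{-1}\E_{\tau^I}\sigma\le2^{-d-2}$ for $I\ne\emptyset$. In the notation of Lemma \ref{lem:CWW},
\[
D\psi_\lambda=\sum_{I\subset J}(-1)^{\#I}\E_{\tau^I}\psi_\lambda\ge\tfrac14
\]
on this cell. The function $S\psi_\lambda$ is constant on cells. By Lemma \ref{lem:CWW}, the cells of this kind with a given $\lambda$ and with $(384\ell)^d(S\psi_\lambda)^2\le1/32$ have total Lebesgue measure at most $Ce^{-2\ell}\int_R\psi_\lambda$. Their $\sigma$-measure, summed over $\lambda$, is therefore at most
\[
Ce^{-2\ell}\sum_\lambda\lambda\int_R\psi_\lambda\le C\Lambda e^{-2\ell}\sigma(R).
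\]
Since $\Lambda\le e^\ell$, the claim follows.

Step 3. We count nested chains. By \eqref{eq:Carleson}, every $R\in\D$ satisfies
\[
\sum_{H\subset R}a_H\sigma(H)\le C\ell\int_RM(\sigma\chi_R)\le C\ell L\,\sigma(R).
\]
Iterating $\ell$ times, we find that the function
\[
\Pi(x)=\sum_{Q\in\mathcal S}\ \sum_{Q\supset H_1\supset\dots\supset H_\ell\ni x}a_{H_1}\cdots a_{H_\ell}
\]
satisfies $\int\Pi\sigma\le(C\ell L)^\ell\int N\sigma$. After enlarging $C$ and discarding a set of $\sigma$-measure $e^{-\ell}\int N\sigma$, we may assume that
\begin{equation}\label{eq:P3}
\Pi(x)\le(C\ell L)^\ell.
\end{equation}

Step 4. Fix a point $x\in\sh\mathcal S$ that has not been discarded, and write $N=N(x)$. Apply Lemma \ref{lem:intervals} to the intervals $[k_i(Q),\tau_i^Q(x)]$, $Q\ni x$, for $i=1,\dots,d$ in turn. We obtain a family $\mathcal S'$ of at least $N/(1+\log_2N)^d$ rectangles. Choose an integer point common to each group. This assigns to every $Q\in\mathcal S'$ a label $\gamma(Q)\in\mathbb Z^d$ such that
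\begin{equation}\label{eq:labels}
k(Q)\le\gamma(Q)\le\tau^Q,\qquad\gamma_i(Q)<\gamma_i(Q')\ \Longrightarrow\ \tau_i^Q<k_i(Q').
\end{equation}
Let $\LL$ be the closure of the set of labels under $\vee$. We claim that
\begin{equation}\label{eq:size}
\#\LL\le C\ell^{3d+1}L.
\end{equation}

Take $c_i$ and $\Gamma$ from Lemma \ref{lem:lattice}$(a)$. Each $\Gamma(j)$ is the maximum of the labels of a family $\mathcal T_j\subset\mathcal S'$ with at most $d$ members. By \eqref{eq:labels},
\begin{equation}\label{eq:order}
j_1\le j_1',\ \dots,\ j_{i-1}\le j_{i-1}',\ j_i<j_i'\quad\Longrightarrow\quad\tau_i^{\mathcal T_j}<k_i^{\mathcal T_{j'}}.
\end{equation}
Let $J=\{i:c_i>\ell\}$, and suppose that $J\neq\emptyset$. Consider the indices $j$ with $j_i<c_i$ for $i\in J$ and $j_i=1$ for $i\notin J$, and put $W_j=W^{\mathcal T_j,J}(x)$. We draw three conclusions from \eqref{eq:order}.
\begin{itemize}
\item We have $\tau_i^{\mathcal T_j}<n$ for $i\in J$, so \eqref{eq:P2} applies to each $W_j$.
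\item The boxes $W_j$ are pairwise disjoint.
\item If $j_i<j'_i$ for all $i\in J$, then $R_m(x)\supset R_{m'}(x)$ for all $m\in W_j$ and $m'\in W_{j'}$.
\end{itemize}
Counting the sequences of $\ell$ indices that increase strictly in every coordinate $i\in J$, we get
\[
\Pi(x)\ge(c\ell^{-d})^\ell\prod_{i\in J}\binom{c_i-1}\ell\ge\Big(c\ell^{-d}\prod_{i\in J}\frac{c_i}{2\ell}\Big)^\ell.
\]
Together with \eqref{eq:P3}, this gives $c_1\cdots c_d\le C\ell^{2d+1}L$, which is also true if $J=\emptyset$. Since $\log L\le\ell$, \eqref{eq:size} follows.

If $\gamma(Q')\le\gamma(Q)$, then $Q'\supset P^Q(x)$ by \eqref{eq:labels}. Among the rectangles with a given label, apply \eqref{eq:P1} to one with the least average of $\sigma$. This shows that each label is used at most $b$ times. Hence $\#\mathcal S'\le b\,\#\LL$, and so $N\le C\ell^{5d+1}L$.

Suppose in addition that the averages $\sigma_Q$ are within a factor $4$ of each other. Then \eqref{eq:P1} also shows that every chain of labels has at most $b$ elements. So the labels split into at most $b$ antichains. By Lemma \ref{lem:lattice}$(b)$, $\#\mathcal S'\le Cb^2(\#\LL)^{1-1/d}$, and hence $N\le C\ell^{6d+1}L^{1-1/d}$.

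Step 5. Let $L_*$ stand for $L$ or $L^{1-1/d}$, according to the case. We have proved that, for all integers $\ell\ge\log\Lambda$,
\begin{equation}\label{eq:tail}
\sigma(\{N>C\ell^{6d+1}L_*\})\le Ce^{-\ell}\int N^d\sigma.
\end{equation}
If the integer $\ell_0$ is a large multiple of $\log\Lambda$, summing \eqref{eq:tail} over $\ell\ge\ell_0$ gives
\[
\int N^d\sigma\le(C\ell_0^{6d+1}L)^d\sigma(\sh\mathcal S)+\frac12\int N^d\sigma.
\]
So $\int N^d\sigma\le\Lambda^C\sigma(\sh\mathcal S)$. We insert this in \eqref{eq:tail} and replace $\ell$ by $\lceil C\ell\rceil$ to obtain \eqref{eq:overlap}.
\end{proof}

Theorem \ref{thm:overlap} will be used through the following embedding. It plays the role that the open property has in the one-parameter proof.

\begin{lemma}\label{lem:embedding}
Let $1<p<\infty$ and $g\ge0$, and put $\Phi_H=g_H^p\sigma_H^{1-p}$. Then
\[
\int\max_{H\ni x}\Phi_H\,dx\le CL(\log\Lambda)^{6d+1}\int g^pw.
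\]
If the maximum is restricted to the rectangles with $\mu<g_H\le2\mu$, for some $\mu>0$, then $L$ can be replaced by $L^{1-1/d}$.
\end{lemma}

\begin{proof}
By \eqref{eq:select}, it suffices to bound $\sum_{Q\in\mathcal S}\Phi_Q|Q|$ for a sparse family $\mathcal S$ of the rectangles concerned. Let $\mathcal S_m$ consist of those $Q\in\mathcal S$ with $2^m<g_Q/\sigma_Q\le2^{m+1}$. In the restricted case, the averages $\sigma_Q$, $Q\in\mathcal S_m$, are within a factor $4$ of each other. So in both cases Theorem \ref{thm:overlap} applies to the subfamilies of $\mathcal S_m$, with the corresponding $L_*$.

Suppose that $0<\theta\le1$ and that $\sigma(E\cap Q)\ge\theta\sigma(Q)$ for all $Q$ in a subfamily $\mathcal S'\subset\mathcal S_m$. Put $N=\sum_{Q\in\mathcal S'}\chi_Q$. Integrating the tail estimate \eqref{eq:overlap}, we get
\[
\theta\int N\sigma\le\int_EN\sigma\le C\ell^{6d+1}L_*\Big(\sigma(E)+e^{-\ell}\int N\sigma\Big).
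\]
With $\ell=C\log(\Lambda/\theta)$ the last term can be absorbed, so
\begin{equation}\label{eq:restricted}
\sum_{Q\in\mathcal S'}\sigma(Q)\le C\theta^{-1}\log^{6d+1}(\Lambda/\theta)\,L_*\,\sigma(E).
\end{equation}

Let $f=g/\sigma$, $E_j=\{f>2^{j-1}\}$ and $\theta_i=2^{-i-2}(i+1)^{-2}$. Then
\[
f\le2^{m-1}+\sum_{i\ge0}2^{m+i}\chi_{E_{m+i}},\qquad\sum_{i\ge0}2^i\theta_i<\tfrac12.
\]
Hence each $Q\in\mathcal S_m$ satisfies $\sigma(E_{m+i}\cap Q)\ge\theta_i\sigma(Q)$ for some $i\ge0$. By \eqref{eq:restricted},
\[
\sum_{Q\in\mathcal S}\Phi_Q|Q|\le CL_*\sum_{i\ge0}\theta_i^{-1}\log^{6d+1}(\Lambda/\theta_i)\sum_m2^{mp}\sigma(E_{m+i}).
\]
The inner sum is at most $C2^{-ip}\int f^p\sigma=C2^{-ip}\int g^pw$. The sum in $i$ then converges because $p>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g\ge0$ and $\int g^pw=1$. In this proof $B$ denotes a quantity of the form $CA^C$, which may change from line to line. It does not depend on the parameter $T\ge2$, which we choose at the end.

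Step 1. We remove some exceptional sets by crude estimates. Put
\[
h=Mg+\sum_i(V_i^\D g)^{1/2}.
\]
The one-dimensional slices of $w$ have dyadic $A_p$ constant at most $A$. Iterating the dyadic form of Buckley's theorem gives $\|M\|_{L^p(w)}\le B$. By interpolation between $\ell^p$ and $\ell^\infty$, the same bound holds on $L^p(w;\ell^2)$. One-dimensional dyadic martingale transforms have norm at most $CA^{1/(p-1)}$ on $L^p(w)$ (see \cite{Lac}), and by Khintchine's inequality so does the dyadic square function. In view of \eqref{eq:V}, we get $\int h^pw\le B$.

For $\mu,\nu\in2^{\mathbb Z}$, let
\[
\R_{\mu\nu}=\{Q:\ \mu<g_Q\le2\mu,\ \nu<w_Q\le2\nu\},\qquad\Omega_{\mu\nu}=\sh\R_{\mu\nu}.
\]
The set $F_\mu=\{\mu<Mg\le2\mu\}$ is contained in $\bigcup_\nu\Omega_{\mu\nu}$. On at least half of each $Q\in\R_{\mu\nu}$ we have $w\le4\nu$. So the crude bound for $M$ gives
\begin{equation}\label{eq:crude}
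w(\sh\F)\le B\nu|\sh\F|\qquad\text{for }\F\subset\R_{\mu\nu}.
\end{equation}
Since $p\le2$, Chebyshev's inequality gives $w\ge w_H/(4A)$ on at least three quarters of every $H$. Let $Y_{\mu\nu}=\Omega_{\mu\nu}\cap\{w\ge\nu/(4A)\}$. Then $\sum_\nu\nu\chi_{Y_{\mu\nu}}\le8Aw$, and \eqref{eq:halo} yields
\begin{equation}\label{eq:total}
\sum_{\mu,\nu}\mu^p\nu|\Omega_{\mu\nu}|\le CA\sum_\mu\mu^pw(\{Mg>\mu\})\le B.
\end{equation}

Define
\[
X_{\mu\nu}=\big(Y_{\mu\nu}\cap\{h>T\mu\}\big)\cup\sh\{H\subset\Omega_{\mu\nu}:w_H>T\nu\}.
\]
By \eqref{eq:halo} and \eqref{eq:crude}, the second set in this union has measure at most $CA\,w(\Omega_{\mu\nu})/(T\nu)\le B|\Omega_{\mu\nu}|/T$. Therefore
\[
\sum_{\mu,\nu}\mu^p\nu|X_{\mu\nu}|\le8A\sum_\mu\mu^pw(\{h>T\mu\})+\frac BT\le\frac BT.
\]
Let $\mathcal G_{\mu\nu}$ consist of those $Q\in\R_{\mu\nu}$ with $|Q\cap X_{\mu\nu}|\le|Q|/4$. By \eqref{eq:halo} and \eqref{eq:crude} again,
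\begin{equation}\label{eq:bad}
\sum_{\mu,\nu}\mu^pw\big(\sh(\R_{\mu\nu}\setminus\mathcal G_{\mu\nu})\big)\le\frac BT.
\end{equation}
Let $\psi_{\mu\nu}$ be the characteristic function of $Y_{\mu\nu}\setminus X_{\mu\nu}$. Its average on each $Q\in\mathcal G_{\mu\nu}$ is at least $1/2$. On its support, $\mu<Mg\le T\mu$ and $\nu/(4A)\le w\le T\nu$. Hence
\begin{equation}\label{eq:bands}
\sum_\nu\psi_{\mu\nu}\le C\log(AT),\qquad\sum_{\mu,\nu}\psi_{\mu\nu}\le C\log^2(AT).
\end{equation}

Step 2. Fix $\mu$ and $\nu$, drop them from the notation, and put $\ell=(2d+2)\log T$. We prove that
\begin{equation}\label{eq:level}
\mu^pw(F\cap\sh\mathcal G)\le C\ell^{3d}\Big(A\sum_{H:\,\mu/T<g_H\le T\mu}\Phi_H(\Delta_H\psi)^2|H|+\frac{\mu^p\nu|\Omega|}T\Big).
\end{equation}
Let $u=g/\mu$ and $v=w\chi_F/\nu$. Form $e_H$ from $u$ and $\psi$ as in \eqref{eq:e}, and set
\[
Z=\Big\{\sum_{H\subset\Omega}e_H\chi_H\le2^{-7}(32\ell)^{-d}\Big\}.
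\]
By the definition of $X$, we have $v_H\le T$ whenever $H\subset\Omega$ and $\psi_H>0$.

On $Z$ we use Lemma \ref{lem:cover} for the family $\mathcal G$, with $G=c_0(u/T,\psi)$ and $\varepsilon=c_0/(4T)$. Every $H\in\mathcal G^\varepsilon$ has $u_H\ge1/2$ and $\psi_H\ge1/4$. Let $\F\subset\mathcal G^\varepsilon$. Applying \eqref{eq:halo} to the level sets of each term of $V_i^\F u$, we get
\[
\int V_i^\F u\le C\int\psi\,V_i^\F u\le CT^2|\sh\F|,
\]
because $h\le T\mu$ on the support of $\psi$. Together with \eqref{eq:V} for $\psi$, this verifies hypothesis $(b)$ if $c_0=c_0(d)$ is small. Lemma \ref{lem:local}, applied to $v/T$, gives $(v\chi_Z)_H\le16dTe^{-\ell}$ for all $H\in\mathcal G^\varepsilon$. Hence
\begin{equation}\label{eq:onZ}
v(Z\cap\sh\mathcal G)\le CT^{2d+1}e^{-\ell}|\Omega|=C|\Omega|/T.
\end{equation}

Off $Z$, we have $v(\Omega\setminus Z)\le C\ell^d\sum_{H\subset\Omega}e_Hv_H|H|$. Define
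\[
s_H=\min\big\{A^{-1}\nu\,u_H^{2-p}\sigma_H^{p-1},\,T^3\big\}+T^{-1}.
\]
For $1<p\le2$ the function $(y,z)\mapsto y^{2-p}z^{p-1}$ is concave, so $(s_H)$ is a supermartingale. This is the essential use of the hypothesis $p\le2$.

If $H\subset\Omega$ and $e_Hv_H\ne0$, then $H$ meets both $F$ and the support of $\psi$. Thus $u_H\le2$ and $v_H\le\min\{T,A\sigma_H^{1-p}/\nu\}$, so that $v_Hs_H\le3$. By Lemma \ref{lem:Merryfield},
\[
v(\Omega\setminus Z)\le C\ell^{3d}\sum_H\frac{u_H^2}{s_H}(\Delta_H\psi)^2|H|.
\]
In the nonzero terms, $u_H\le T$. If $u_H\le1/T$, then $u_H^2/s_H\le1/T$. Otherwise
\[
\frac{u_H^2}{s_H}\le\frac{A\Phi_H}{\mu^p\nu}+\frac1T.
\]
By \eqref{eq:Bessel}, $\sum_H(\Delta_H\psi)^2|H|\le2^d|\Omega|$. Adding \eqref{eq:onZ} and multiplying by $\mu^p\nu$ proves \eqref{eq:level}.

Step 3. Choose $T=CA^C\ge A$ so large that $\ell^{3d}B/T\le C$. Then $\ell$ and $\log\Lambda$ are both comparable to $\log(e+A)$. By \eqref{eq:total} and \eqref{eq:bad}, the error terms add up to at most $C$.

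By \eqref{eq:Bessel} and \eqref{eq:bands}, the sequence $\sum_{\mu,\nu}(\Delta_H\psi_{\mu\nu})^2$ is $C\ell^2$-Carleson. We sum \eqref{eq:level} over $\mu$ and $\nu$, and use \eqref{eq:Carleson} and Lemma \ref{lem:embedding}:
\[
\int(Mg)^pw\le C+CA\ell^{3d+2}\int\max_{H\ni x}\Phi_H\,dx\le CAL\,\ell^{9d+3}.
\]
This is \eqref{eq:strong}.

For \eqref{eq:weak}, fix $\mu$ and sum only over $\nu$. The sequence $\sum_\nu(\Delta_H\psi_{\mu\nu})^2$ is $C\ell$-Carleson. The range $\mu/T<g_H\le T\mu$ splits into $C\ell$ ranges to which the second part of Lemma \ref{lem:embedding} applies. Hence
\[
\mu^pw(F_\mu)\le CAL^{1-1/d}\,\ell^{9d+3}.
\]
Since $\{Mg>\mu\}=\bigcup_{j\ge0}F_{2^j\mu}$, we obtain \eqref{eq:weak}.

Finally, the upper bounds in \eqref{eq:exponents} follow from \eqref{eq:strong}, \eqref{eq:weak} and \eqref{eq:FW}. The lower bounds come from the one-dimensional examples of \cite{Buc} and from Example \ref{ex:power}.
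\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Let $g\ge0$. For $\mu,\lambda\in2^{\mathbb Z}$, let $\R$ be the family of rectangles with $\mu<g_Q\le2\mu$ and $\lambda\le\sigma_Q<2\lambda$, and put $\Omega_{\mu\lambda}=\sh\R$. We apply Lemma \ref{lem:cover} with $G=2^{-d}\psi_\lambda$ and $\varepsilon=2^{-d-2}$. Hypothesis $(b)$ holds by \eqref{eq:V}. If $H\in\R^\varepsilon$, then $(\psi_\lambda)_H\ge1/4$. So $\sigma_H\ge\lambda/(4\Lambda)$, and
\[
w_H\le A(4\Lambda/\lambda)^{p-1}\le CA^2\lambda^{1-p}.
\]
Lemma \ref{lem:cover} and \eqref{eq:halo} now give
\[
w(\Omega_{\mu\lambda})\le CA^2\lambda^{1-p}|\Omega_{\mu\lambda}|\le CA^2\lambda^{1-p}\int_{\Omega_{\mu\lambda}}\psi_\lambda.
\]
For fixed $\lambda$, a geometric sum gives $\sum_\mu\mu^p\lambda^{1-p}\chi_{\Omega_{\mu\lambda}}(x)\le C\max_{H\ni x}\Phi_H$. By \eqref{eq:psi},
\[
\int(Mg)^pw\le C\sum_{\mu,\lambda}\mu^pw(\Omega_{\mu\lambda})\le CA^2\log\Lambda\int\max_{H\ni x}\Phi_H\,dx.
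\]
Lemma \ref{lem:embedding} and \eqref{eq:FW} complete the proof.
\end{proof}

\begin{remark}
The proofs use only the dyadic structure. The estimates therefore hold as well on the group $\mathbb Q_2^d$ with Haar measure, with products of balls as base sets. This is the $d$-parameter version of one of the examples in \cite{PR}.
\end{remark}

\end{document}
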